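```latex
\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title[Hidden solitons and WKB breakdown]
{Hidden solitons and breakdown of the WKB approximation for the focusing
NLS equation with analytic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semiclassical focusing cubic Schr\"odinger equation and its
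Dirac (or Zakharov--Shabat) operator for analytic WKB data. Dubrovin, Grava,
Klein and Moro conjectured that the density and the velocity converge to the
solution of the elliptic limit system up to the time of gradient catastrophe.
We disprove this conjecture. In a ball of analytic data for which the limit
system has global analytic solutions, convergence fails after a finite time on
an open and dense set. We also give counterexamples whose catastrophe time is
finite, and later than the time of failure by an arbitrarily large factor. The
cause is a complex zero of the initial density close to the real axis. Such a
zero is harmless for the limit system, but it gives the Dirac operator at least
a constant times $1/h$ eigenvalues at a fixed distance from the real axis.
\end{abstract}

\maketitle

\section{Introduction}

Consider the focusing nonlinear Schr\"odinger (NLS) equation with WKB data,
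\begin{equation}\label{nls}
ih\psi_t+\frac{h^2}{2}\psi_{xx}+|\psi|^2\psi=0,\qquad
\psi(0,x)=\sqrt{\rho_0(x)}\,e^{iS(x)/h},
\end{equation}
where $h>0$ is small, and where $\rho_0>0$ and $u_0=S'$ are real analytic
functions on $\R$ which do not depend on $h$. The flow preserves the spectrum
of the Dirac (or Zakharov--Shabat) operator
\begin{equation}\label{dirac}
P(h)=\begin{pmatrix}-hD_x&-i\psi\\-i\bar\psi&hD_x\end{pmatrix},
\qquad D_x=-i\partial/\partial x,
\end{equation}
whose non-real eigenvalues correspond to solitons \cite{ZS}. As $h\to0$, the
density $\rho^h=|\psi|^2$ and the velocity $u^h=h\im(\psi_x/\psi)$ formally
converge to the solution of
\begin{equation}\label{euler}
\rho_t+(\rho u)_x=0,\qquad u_t+uu_x=\rho_x,\qquad
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{equation}
This system is elliptic, which is the reason for assuming analyticity. Its
solution stays regular until a time $t_0$, the time of \emph{gradient
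catastrophe}.

For analytic data the formal limit is correct on a short time interval, by work
of G\'erard \cite{Ge} and Thomann \cite{Th}. It is generally expected to remain
correct until $t_0$. This expectation underlies the theory of critical behavior
of Dubrovin, Grava and Klein \cite{DGK}. It was stated precisely by Dubrovin,
Grava, Klein and Moro for a class of Hamiltonian systems, with NLS as the main
example. For \eqref{nls} it reads as follows.

\medskip\noindent
\textbf{Conjecture} (\cite[Main Conjecture, Part 2]{DGKM}).
\emph{For analytic data independent of $h$, the pair $(\rho^h,u^h)$ converges
to $(\rho,u)$ uniformly on compact subsets of $[0,t_0)\times\R$.}
\medskip

The conjecture is supported by numerical experiments and by the
Riemann--Hilbert analyses of Kamvissis, McLaughlin and Miller \cite{KMM},
Tovbis, Venakides and Zhou \cite{TVZ}, and Bertola and Tovbis \cite{BT}. Apart
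from explicitly solvable cases, these works replace the scattering data of
\eqref{dirac} by a WKB approximation. Whether that step is legitimate has been
a main motivation for the rigorous semiclassical study of $P(h)$, as carried
out by Fujii\'e and Kamvissis \cite{FK}, by Fujii\'e, Hatzizisis and Kamvissis
\cite{FHK} following Bronski \cite{Br} and Miller \cite{Mi}, and by Hirota and
Wittsten \cite{HW}. The last paper shows that for real double-lobe potentials
an exponentially small term decides whether eigenvalues leave the imaginary
axis. Immediate breakdown has been observed \cite{CM} and proved \cite{JM} for
certain non-analytic data. We know of no earlier example of breakdown before
$t_0$ for analytic data.

We show that the conjecture is false. The simplest counterexample is a
double-lobe pulse with a linear chirp,
\begin{equation}\label{example}
\psi(0,x)=\kappa\sqrt{x^2+\ve^2}\;e^{-x^2/2}\,e^{ix^2/2h},
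\end{equation}
where $\kappa>0$ is small, $0<\ve<\ve_0(\kappa)$, and both are independent of
$h$. Here $\rho_0$ and $u_0$ are entire, and the solution of \eqref{euler} is
global, analytic, and decays like $1/t$. The solution of \eqref{nls} does not
decay. By scaling, one may equally take $\kappa=1$ and a large chirp.

\subsection{Statement of results}
Let $D=\{x\in\C:|\im x|<2\}$. Denote by $\cY$ the Banach space of holomorphic
functions $f$ on $D$ which are real on $\R$ and satisfy $(1+|x|)^6f(x)\to0$ at
infinity, with norm
$$
\|f\|=\sup_{x\in D}\,(1+|x|)^6|f(x)|<\infty .
$$
We call $(\rho_0,u_0)$ \emph{admissible} if $\rho_0\in\cY$ is positive on $\R$
and $u_0$ is holomorphic in $D$, real on $\R$, and has bounded derivative. We
define $t_0$ as the supremum of all $T$ such that \eqref{euler} has a real
analytic solution on $[0,T]\times\R$ with $\rho$ and $u_x$ bounded. Such a
solution is unique, since its Taylor series at $t=0$ is determined by the data.

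\begin{dfn}
Let $\delta>0$ be a small absolute constant. We denote by $\cB$ the set of
pairs $(\rho_0,u_0)$ such that $\rho_0$ and $u_0-x$ belong to $\cY$,
$$
\|\rho_0\|+\|u_0-x\|<\delta,
$$
and $\rho_0\ge0$ on $\R$, $\rho_0\not\equiv0$. It carries the topology of
$\cY\times\cY$. The subset where $\rho_0>0$ on $\R$ is denoted by $\cB_+$.
A pair $(\rho_*,u_*)\in\cB$ is a \emph{vacuum datum} if $\rho_*$ has exactly
one real zero $x_*$, and $\rho_*''(x_*)>0$.
\end{dfn}

In Section \ref{sec:euler} we check that for all data in $\cB$,
\begin{equation}\label{decay}
t_0=\infty,\qquad 0\le\rho(t,x)\le\frac{2\delta}{1+t}.
\end{equation}
The conjecture therefore predicts convergence for all times. Our main result,
proved in Section \ref{sec:eigen}, says that this is generically wrong.

\begin{thm}\label{thm:main}
There is an open and dense subset $\cO$ of $\cB_+$, containing every element of
$\cB_+$ which is sufficiently close to any given vacuum datum, with the
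following property. For each datum in $\cO$ there are $c,T,h_0>0$ such that:
\begin{itemize}
\item[(a)] For $0<h\le h_0$, the operator $P(h)$ has at least $c/h$
eigenvalues, counted with multiplicity, in a fixed compact subset of
$\{\im\lambda>0\}$.
\item[(b)] For $0<h\le h_0$,
$$
\int|\psi(t,x)|^4\,dx\ge c\quad(t\ge0),\qquad
\int x^2\big(\rho^h-\rho\big)(t,x)\,dx\ge ct^2\quad(t\ge T).
$$
\item[(c)] For every $t\ge T$ there is a compact interval $I$ such that
$(\rho^h,u^h)(t,\cdot)$ does not converge to $(\rho,u)(t,\cdot)$ uniformly on
$I$ along any sequence $h\to0$.
\end{itemize}
\end{thm}

Part (c) contradicts the conjecture. Part (b) shows that the discrepancy is
macroscopic, since the limit system even gives the wrong width for the pulse.
The theorem applies to \eqref{example}, because $(\kappa^2x^2e^{-x^2},x)$ is a
vacuum datum.

Neither the unbounded velocity nor the absence of a catastrophe is essential.
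The next result is proved in Section \ref{sec:finite}.

\begin{thm}\label{thm:finite}
There is a $T>0$ such that for every $T_1>T$ one can find an admissible datum,
with $\rho_0$ entire and of Gaussian decay and with $u_0$ bounded, for which
$T_1<t_0<\infty$ and the conclusion of Theorem \ref{thm:main}(c) holds at
$t=T$.
\end{thm}

A positive density close to a vacuum datum has two simple zeros near $x_*$.
They are regular points for \eqref{euler}, but they are branch points of the
amplitude $\sqrt{\rho_0}$. The following complement shows that within $\cB$
such branch points are the only obstruction. Its proof uses the methods of
\cite{Ge,Gre} and is given in the appendix.

\begin{prop}\label{prop:positive}
Let $q_0$ be a complex valued holomorphic function on $D$ with
$(1+|x|)^3|q_0|\le\delta^{1/2}$, and let $\|u_0-x\|<\delta$. For
$0<h\le1$ let $\psi$ solve the NLS equation with data $q_0e^{iS/h}$, and let
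$(\rho,u)$ solve \eqref{euler} with $\rho_0=|q_0|^2$. Then
$|\rho^h-\rho|\le Ch/(1+t)$ for all $t\ge0$, we have $u^h\to u$ locally
uniformly where $\rho>0$, and $P(h)$ has no eigenvalues with $\im\lambda>0$.
\end{prop}

For instance, replace $\sqrt{x^2+\ve^2}$ in \eqref{example} by $x+i\ve$. This
leaves the density unchanged and changes the velocity by $O(h)$. All the
solitons then disappear, and the solution follows \eqref{euler} for all time.
Thus the solitons of Theorem \ref{thm:main} cannot be detected from the limit
system, and we call them \emph{hidden}.

Heuristically, a branch point at height $\ve$ emits a wave of size
$e^{-O(\ve)/h}$. The expansion of the pulse stretches this wave until its
wavenumber enters the band of modulational instability, where it is amplified
by a factor $e^{c/h}$ with $c$ independent of $\ve$. The proof does not follow
this wave. Instead we estimate the conserved scattering coefficient
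$a(\lambda)$ at one well chosen point in two ways. An exact WKB computation at
$t=0$ gives a lower bound, while the conjectured convergence at a late time
would give a smaller upper bound. Both estimates are proved in Section
\ref{sec:wkb}.

Several ingredients are adapted from known ideas. The lower bound is a variant
of the computation of exponentially small transition amplitudes in adiabatic
theory, see Joye, Kunz and Pfister \cite{JKP}, applied to a quasimode of the
kind found by Davies \cite{Da}. Global smooth solutions with expanding velocity
are known for ordinary gas dynamics from Serre \cite{Se} and Grassin
\cite{Gra}. Our existence proof is a Cauchy--Kovalevskaya argument in the style
of Nishida \cite{Ni}.

\begin{rmk}
We do not determine the first time of failure, nor the limit after that time.
We also do not decide the Painlev\'e I asymptotics at the catastrophe point
(Part 3 of the conjecture in \cite{DGKM}), or the case $S=0$. The density of
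$\cO$ comes from the tails of $\rho_0$, where a small perturbation in $\cY$ can
create a zero. By Proposition \ref{prop:positive} it has no counterpart among
densities without zeros in $D$.
\end{rmk}

\section{Exact WKB analysis}\label{sec:wkb}

\subsection{The scattering coefficient}
Let $(\rho_0,u_0)$ be admissible and put $A=\sqrt{\rho_0}$. A nonnegative
function satisfies $|\rho_0'(x)|^2\le C\rho_0(x)\sup_{[x-1,x+1]}
(|\rho_0|+|\rho_0''|)$ by Taylor's formula. Hence
\begin{equation}\label{Adecay}
A+|A'|=O\big((1+|x|)^{-3}\big)\quad\text{on }\R .
\end{equation}
It follows that \eqref{nls} has a unique global solution which is continuous in
time with values in $\{\psi\in H^1:x\psi\in L^2\}\subset L^1$, and that the
usual conservation laws and the virial identity hold \cite{Caz}.

We always write $\mu=\im\lambda$ and assume $\mu>0$. The equation
$P(h)\varphi=\lambda\varphi$ reads
\begin{equation}\label{zs}
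h\varphi'=\begin{pmatrix}-i\lambda&\psi\\-\bar\psi&i\lambda\end{pmatrix}\varphi .
\end{equation}
Let $\varphi_\pm$ be the Jost solutions, with
$\varphi_-\sim e^{-i\lambda x/h}(1,0)$ at $-\infty$ and
$\varphi_+\sim e^{i\lambda x/h}(0,1)$ at $+\infty$, and set
$$
a(\lambda)=\det(\varphi_-,\varphi_+)
=\lim_{x\to+\infty}e^{i\lambda x/h}(\varphi_-)_1(x).
$$
We use the following standard facts \cite{ZS,FT}. The function $a$ is
holomorphic in the upper half plane, and its zeros are the eigenvalues of
$P(h)$, with algebraic multiplicity. It does not depend on $t$. (This extends
from Schwartz solutions to ours because $a$ is continuous in $\psi\in L^1$.)

By \eqref{zs} we have $h(|\varphi|^2)'=2\mu(|\varphi_1|^2-|\varphi_2|^2)$.
Therefore
\begin{equation}\label{mono}
x\mapsto e^{-\mu x/h}|\varphi(x)|\quad\text{is nonincreasing for every
solution }\varphi,
\end{equation}
and in particular $|a|\le1$.

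\subsection{Exact WKB solutions}
Suppose that $\psi=Ae^{iS/h}$ with $A=\sqrt\rho$ and $S'=u$. The substitution
$\varphi=\operatorname{diag}(e^{iS/2h},e^{-iS/2h})f$ is unitary on $\R$ and has
determinant one. It turns \eqref{zs} into
\begin{equation}\label{system}
hf'=Mf,\qquad M=\begin{pmatrix}-ip&A\\-A&ip\end{pmatrix},\qquad
p=\lambda+\frac u2 .
\end{equation}
The eigenvalues of $M$ are $\pm i\omega$, where $\omega^2=p^2+\rho$. For real
$x$ we have
\begin{equation}\label{omega}
\re\omega\,\im\omega=\mu\re p,\qquad
0\le\mu-|\im\omega|\le\mu\min\Big(1,\frac{\rho}{(\re p)^2}\Big).
\end{equation}
Indeed, $2(\im\omega)^2=|\omega^2|-\re\omega^2$ is a nonincreasing function of
$\rho$, so $|\im\omega|\le\mu$, strictly if $\rho>0$. This gives
$(\re\omega)^2\le(\re p)^2+\rho$, and the last inequality follows from the
identity in \eqref{omega}.

Along a path on which $\omega\ne0$, choose continuous determinations of
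$\omega$ and $\theta$, and define
$$
z=\int\omega\,dx,\qquad e^{2i\theta}=\frac{p+iA}{\omega},\qquad
e_+=\begin{pmatrix}\sin\theta\\i\cos\theta\end{pmatrix},\qquad
e_-=\begin{pmatrix}\cos\theta\\-i\sin\theta\end{pmatrix}.
$$
Then $Me_\pm=\pm i\omega e_\pm$, $e_\pm'=\pm\theta'e_\mp$,
$\det(e_+,e_-)=-i$ and
\begin{equation}\label{thetaprime}
\theta'=\frac{pA'-Ap'}{2\omega^2}.
\end{equation}

\begin{lem}\label{lem:volterra}
Let $\Gamma$ be a locally Lipschitz path which starts at $+\infty$ or $-\infty$
along the real axis. Suppose that $\omega\neq0$ on $\Gamma$, that $\theta'$ is
integrable on $\Gamma$, and that $\im z$ is strictly decreasing along $\Gamma$.
Then \eqref{system} has a solution $f=e^{iz/h}(\alpha e_++\beta e_-)$ on
$\Gamma$ with
\begin{equation}\label{volterra}
\alpha(x)=1+\int^x\theta'\beta\,dy,\qquad
\beta(x)=-\int^xe^{2i(z(y)-z(x))/h}\theta'(y)\alpha(y)\,dy,
\end{equation}
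where the integrals run along $\Gamma$ from its initial end. The functions
$\alpha,\beta$ are uniformly bounded, and $\alpha\to1$ uniformly on $\Gamma$ as
$h\to0$.
\end{lem}

\begin{proof}
For $f$ of this form, \eqref{system} is equivalent to $\alpha'=\theta'\beta$
and $\beta'+2i\omega\beta/h=-\theta'\alpha$. The exponential in
\eqref{volterra} has modulus at most one. So iteration gives a solution bounded
by $\exp\int_\Gamma|\theta'|\,|dy|$. The exponential tends to zero for $y\ne
x$. Dominated convergence therefore gives first $\beta(x)\to0$ for every $x$,
and then $\int_\Gamma|\theta'\beta|\,|dy|\to0$.
\end{proof}

The first application is the ordinary WKB formula, valid far from the real
axis.

\begin{lem}\label{lem:large}
For admissible data and $\mu^2>\sup_\R\rho_0$,
$$
\lim_{h\to0}h\log|a(\lambda)|=\int_\R\big(|\im\omega|-\mu\big)\,dx .
$$
\end{lem}

\begin{proof}
Take $\omega=-p\sqrt{1+\rho_0/p^2}$. It is never real, since $p^2$ can be real
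only when it equals $-\mu^2$. Hence $\im\omega<0$ on $\R$. By \eqref{Adecay}
and \eqref{thetaprime}, Lemma \ref{lem:volterra} applies with $\Gamma=\R$. At
both ends $e^{2i\theta}\to-1$, so $e_+\to\pm(1,0)$ and the first component of
$e_-$ tends to zero. Thus $f$ corresponds to a multiple of $\varphi_-$, and
$|a|=|\alpha(+\infty)|\exp\big(h^{-1}\int(|\im\omega|-\mu)\,dx\big)$.
\end{proof}

\subsection{The contribution of a complex zero}
The next proposition is the key estimate. It says that near a vacuum datum,
$h\log|a|$ is almost zero just above the real axis. We formulate it for
sequences in order to use it for both theorems.

\begin{prop}\label{prop:lower}
Let $(\rho_*,u_*)$ be a vacuum datum, and let $\lambda_0\in\R$ satisfy
$\lambda_0+u_*(x_*)/2\ne0$. Given $R_0,K_0>0$, there are $K,\mu_0>0$ with the
following property. Let $(\rho_n,u_n)$ be admissible data converging to
$(\rho_*,u_*)$ locally uniformly in $D$, such that
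\begin{equation}\label{tails}
\pm\Big(\lambda_0+\frac{u_n(x)}2\Big)\ge1\ \text{ for }\pm x\ge R_0,\qquad
\int_{|x|\ge R_0}\frac{\rho_n\,dx}{(\lambda_0+u_n/2)^2}\le K_0 .
\end{equation}
If $0<\mu<\mu_0$, then for all sufficiently large $n$ the scattering
coefficient of the datum $(\rho_n,u_n)$ satisfies
$$
\lim_{h\to0}h\log|a(\lambda_0+i\mu)|\ge-K\mu .
$$
\end{prop}

\begin{proof}
\emph{Step 1: the phase.} Since $\delta$ is small, $u_*'\ge1/2$ on $\R$. So
$p_*=\lambda_0+u_*/2$ has exactly one real zero $x_1$, which is simple and
different from $x_*$. Hence $\omega_*=(p_*^2+\rho_*)^{1/2}$ is positive on
$\R$. Put $d=|x_*-x_1|$. As $|p_*|/\omega_*\to1$ at infinity, we can fix
$R>\max(|x_1|,|x_*|)$ such that
\begin{equation}\label{choiceR}
\int_{x_1}^{R}\frac{|p_*|}{\omega_*}\,dx>d+3,\qquad
\int_{-R}^{x_1}\frac{|p_*|}{\omega_*}\,dx>d+3 .
\end{equation}
Choose a thin open rectangle $Q\supset[-R,R]$, symmetric about $\R$, on whose
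closure $\omega_*$ is holomorphic, $\re\omega_*>0$, and $\rho_*$ has no zero
other than $x_*$.

From now on $\mu$ is small and fixed, $n$ is large depending on $\mu$,
$\lambda=\lambda_0+i\mu$, and $p,\omega,A$ refer to $(\rho_n,u_n)$. The
function $\re p$ has exactly one real zero $x_1'$, which tends to $x_1$ as
$n\to\infty$, and there $\rho_n>\mu^2$. Thus $\omega^2\notin(-\infty,0]$ on
$\R$, and we take the determination with $\re\omega>0$. It is holomorphic with
positive real part on $Q$ as well. Consequently
$$
z(x)=\int_{x_1'}^x\omega\,dy
$$
is injective on the convex set $Q$. By Rouch\'e's theorem, $z(Q)$ contains a
neighborhood, independent of $\mu$ and $n$, of the real segment with endpoints
$\int_{x_1}^{\pm R}\omega_*\,dy$.

On $\R$, the function $\re z$ is increasing, and by \eqref{omega} the function
$\im z$ is strictly decreasing to the left of $x_1'$ and strictly increasing to
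the right of it. So $z(\R)$ is the graph of a function $g$ with these
monotonicity properties.

By Hurwitz's theorem $\rho_n$ has exactly two zeros in $Q$, and they tend to
$x_*$. They are not real, so they form a pair $x_c,\bar x_c$ of simple zeros
with $\im x_c>0$. The point $z_c=z(x_c)$ lies strictly above the graph of $g$.
From \eqref{omega} and \eqref{choiceR} we get
\begin{equation}\label{heights}
\im z_c\le(d+1)\mu,\qquad \im z(\pm R)\ge(d+3)\mu .
\end{equation}

\emph{Step 2: the path.} Consider the graph of
$$
\tilde g(s)=\max\Big(g(s),\ \im z_c+\mu\frac{|s-\re z_c|}{1+|s-\re z_c|}\Big).
$$
Both functions in the maximum are first strictly decreasing and then strictly
increasing. Hence so is $\tilde g$, and its minimum is attained at $\re z_c$,
where the graph passes through $z_c$. By \eqref{heights}, $\tilde g=g$ outside
the interval $[\re z(-R),\re z(R)]$. Over this interval, the region between the
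two graphs lies within $O(\mu)$ of the real axis. It is therefore the image of
a subset of $Q\cap\{\im x\ge0\}$.

Let $\Gamma$ be the path in the $x$-plane corresponding to the graph of
$\tilde g$. It coincides with $\R$ outside $[-R,R]$ and passes through $x_c$.
Between $\R$ and $\Gamma$ the amplitude $A$ is holomorphic, and it is
continuous up to $x_c$. Solutions of \eqref{system} thus extend to $\Gamma$,
with constant Wronskian. Since $A$ has a square root branch point at $x_c$ and
$p(x_c)\ne0$, near this point
\begin{equation}\label{branch}
\frac{d\theta}{dz}=\frac b2(z-z_c)^{-1/2}+O(1),\qquad b\ne0,
\end{equation}
where the root is continued from one side of $z_c$ to the other by passing
below $z_c$. Together with \eqref{Adecay} and \eqref{thetaprime}, this shows
that $\theta'$ is integrable on $\Gamma$.

\emph{Step 3: the Wronskian.} Apply Lemma \ref{lem:volterra} to the two halves
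of $\Gamma$, each oriented towards $x_c$. We obtain solutions
$f_\pm=e^{iz/h}(\alpha_\pm e_++\beta_\pm e_-)$ with
$|f_\pm|\sim e^{-\im z/h}$ at $\pm\infty$. They decay there, so they correspond
to multiples of $\varphi_\pm$. Comparing with $|\varphi_\pm|\sim e^{\mp\mu
x/h}$ gives
$$
|a(\lambda)|=|\det(f_-,f_+)|
\exp\Big(\frac1h\int_\R(|\im\omega|-\mu)\,dx\Big).
$$
We evaluate the determinant at $x_c$:
$$
\det(f_-,f_+)=-ie^{2iz_c/h}(\alpha_-\beta_+-\beta_-\alpha_+)(x_c).
$$
Near $z_c$ we have $\im(z-z_c)\ge c\,|z-z_c|$ on the path, for some $c>0$. Away
from $z_c$, the quantity $\im(z-z_c)$ has a positive lower bound. By
\eqref{branch} it follows that
$\int_\Gamma|e^{2i(z-z_c)/h}\theta'|\,|dx|=O(h^{1/2})$. Since
$\alpha_\pm\to1$ uniformly, \eqref{volterra} yields
$$
(\alpha_-\beta_+-\beta_-\alpha_+)(x_c)
=\int_\Gamma e^{2i(z-z_c)/h}\,d\theta+o(h^{1/2}).
$$
The term $O(1)$ in \eqref{branch} contributes $O(h)$ to this integral. In the
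remaining term, we rotate both halves of the path onto the vertical ray above
$z_c$. The root has opposite signs on the two halves, and the orientations are
opposite too, so their contributions add. The sum has modulus
$|b|\int_0^\infty s^{-1/2}e^{-2s/h}\,ds$, up to an exponentially small error.
We have proved that
\begin{equation}\label{aformula}
|a(\lambda)|=\big(|b|+o(1)\big)\Big(\frac{\pi h}2\Big)^{1/2}
\exp\frac1h\Big(\int_\R(|\im\omega|-\mu)\,dx-2\im z_c\Big).
\end{equation}
By \eqref{omega} and \eqref{tails}, the integral is at least
$-(2R_0+K_0)\mu$. In view of \eqref{heights}, the proposition holds with
$K=2R_0+K_0+2(d+1)$.
\end{proof}

\subsection{An upper bound at later times}
The second estimate uses no analyticity and no information outside a compact
interval.

\begin{prop}\label{prop:upper}
Let $\psi$ solve \eqref{nls}. Suppose that at some fixed time, along a sequence
$h\to0$, the pair $(\rho^h,u^h)$ converges uniformly on a compact interval $I$
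to a $C^1$ pair $(\rho,u)$ with $0<\rho<\mu^2$ on $I$. Then along this sequence
$$
\limsup h\log|a(\lambda)|\le\int_I\big(|\im\omega|-\mu\big)\,dx,\qquad
\omega^2=\Big(\lambda+\frac u2\Big)^2+\rho .
$$
\end{prop}

\begin{proof}
We compute $a$ at the given time. For small $h$ the function $\psi$ has no
zeros on $I$. There \eqref{zs} is unitarily equivalent to $hf'=M^hf$, where
$M^h$ converges uniformly to the matrix $M$ of \eqref{system} formed with
$(\rho,u)$. Since $\omega\ne0$ on $I$, the matrix $E=(e_+,e_-)$ is $C^1$ and
invertible, and
$$
h(E^{-1}f)'=\big(\operatorname{diag}(i\omega,-i\omega)+o(1)\big)E^{-1}f .
$$
By Gronwall's inequality, $|\varphi_-|$ grows across $I$ by at most a factor
$\exp\big(h^{-1}(\int_I|\im\omega|\,dx+o(1))\big)$. On the two components of
$\R\setminus I$ we use \eqref{mono}.
\end{proof}

\section{Solutions of the limit system}\label{sec:euler}

\subsection{Lagrangian coordinates}
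Let $X(t,\xi)$ be the particle path starting at $\xi$. As long as $X_\xi>0$,
the system \eqref{euler} is equivalent to
\begin{equation}\label{lagr}
X_{tt}=\frac1{X_\xi}\Big(\frac{\rho_0}{X_\xi}\Big)_\xi,\qquad
X(0,\xi)=\xi,\quad X_t(0,\xi)=u_0(\xi),
\end{equation}
with $\rho(t,X)=\rho_0/X_\xi$ and $u(t,X)=X_t$. Note that $\rho_0$ appears in
\eqref{lagr}, but $\sqrt{\rho_0}$ does not. We shall twice reduce this equation
to the system
\begin{equation}\label{ck}
j_\tau=y_\xi,\qquad
y_\tau=-\gamma(\tau)y+\frac1{J_0+j}\Big(\frac r{J_0+j}\Big)_\xi,\qquad
(j,y)|_{\tau=0}=(0,y_0).
\end{equation}

\begin{lem}\label{lem:ck}
Given $\tau_1,M_0>0$, there is an $\eta\in(0,1)$ with the following property.
Let $r(\xi)$, $y_0(\xi)$ and $J_0(\tau,\xi)$ be holomorphic in $|\xi|<2$, let
$J_0$ and $\gamma\ge0$ be analytic in $\tau\in[0,\tau_1)$, and suppose that
$$
|r|\le\eta^2,\qquad|y_0|\le\eta^2,\qquad 1/2\le|J_0|\le M_0 .
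$$
Then \eqref{ck} has an analytic solution for $0\le\tau<\tau_1$ and $|\xi|<1/2$,
with $|j|,|y|\le1/4$. It depends continuously on $(r,y_0)$ in the supremum
norm.
\end{lem}

\begin{proof}
Put $Y=y/\eta$, $J=J_0+j$ and
$G(\tau,\tau')=\exp(-\int_{\tau'}^\tau\gamma)\in(0,1]$. Then \eqref{ck} becomes
$$
j=\eta\int_0^\tau Y_\xi\,d\tau',\qquad
Y=G(\tau,0)\frac{y_0}\eta+\eta\int_0^\tau G(\tau,\tau')\frac1J
\Big(\frac{r/\eta^2}J\Big)_\xi\,d\tau' .
$$
Let $\varrho=1-|\xi|-\tau/(2\tau_1)$. On the set where $\varrho>0$ and
$\tau<\tau_1$ we consider continuous functions which are holomorphic in $\xi$,
with the norm $\sup(|F|+\varrho^{1/2}|F_\xi|)$. By Cauchy's inequality this
norm also controls $\varrho^{3/2}|F_{\xi\xi}|$. For fixed $\xi$ we have
$$
\int_0^\tau\varrho^{-1/2}\,d\tau'\le4\tau_1,\qquad
\int_0^\tau\varrho^{-3/2}\,d\tau'\le4\tau_1\,\varrho(\tau,\xi)^{-1/2}.
$$
On the ball of radius $1/4$ we have $|J|\ge1/4$. Hence the right sides of the
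integral equations have norm at most $C\eta$ on this ball, and Lipschitz
constant at most $C\eta$, where $C=C(\tau_1,M_0)$. For small $\eta$ the
contraction principle gives the solution and its continuous dependence on the
data. The same iteration can be restarted at any time, with complex $\tau$ near
that time, which shows that the solution is analytic in $\tau$.
\end{proof}

\subsection{Expanding data}
To solve \eqref{lagr} for data in $\cB$ we substitute
\begin{equation}\label{lens}
X=(1+t)Z,\qquad\tau=2-2(1+t)^{-1/2}\in[0,2),\qquad y=Z_\tau,\qquad j=Z_\xi-1 .
\end{equation}
A direct computation gives
$$
X_t=Z+(1+t)^{-1/2}y,\qquad
X_{tt}=(1+t)^{-2}\Big(y_\tau+\frac y{2-\tau}\Big).
$$
Thus \eqref{lagr} becomes \eqref{ck} with $J_0=1$, $\gamma=(2-\tau)^{-1}$,
$r=\rho_0$ and $y_0=u_0-\xi$. For small $\delta$, Lemma \ref{lem:ck} applies
with $\tau_1=2$ in the disc of radius two about every real point. The local
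solutions are real on $\R$. They agree on overlaps, because they are analytic
in time and have the same Taylor series at $t=0$. We obtain a global real
analytic solution with
\begin{equation}\label{flow}
\Big|\frac{X_\xi}{1+t}-1\Big|\le\frac14,\qquad
\Big|\frac X{1+t}-\xi\Big|+|X_t-\xi|\le C .
\end{equation}
The derivative $u_x=X_{t\xi}/X_\xi$ is bounded by Cauchy's inequality. This
proves \eqref{decay}. On bounded time intervals, \eqref{flow} also gives
$\rho=O(|x|^{-6})$ and $u=O(|x|)$ at infinity, which justifies the integrations
by parts below.

\subsection{The WKB exponent}
For $(\rho_0,u_0)\in\cB$ and $\im\lambda>-1/8$ define
\begin{equation}\label{Lambda}
\Lambda(\lambda)=\im\int_{\R+i}p\Big(\sqrt{1+\rho_0/p^2}-1\Big)\,dx,\qquad
p=\lambda+\frac{u_0}2 .
\end{equation}
On the line $\R+i$ we have $\im p\ge1/4$ and $|\rho_0|\le\delta$. Hence
$\Lambda$ is bounded and harmonic, and it depends continuously on the datum.

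\begin{lem}\label{lem:Lambda}
Let $(\rho_0,u_0)\in\cB$. The function $\Lambda$ is negative on some real
interval. Moreover, if $t\ge0$ and $\mu^2>\sup_x\rho(t,x)$, then
\begin{equation}\label{conserved}
\Lambda(\lambda)=\int_\R\big(|\im\omega|-\mu\big)\,dx,\qquad
\omega^2=\Big(\lambda+\frac{u(t,x)}2\Big)^2+\rho(t,x).
\end{equation}
\end{lem}

\begin{proof}
Take $\omega=p\sqrt{1+\rho/p^2}$, which has positive imaginary part on $\R$.
For $\mu\ge1$ we may move the contour in \eqref{Lambda} to $\R$, which gives
\eqref{conserved} at $t=0$. From \eqref{euler} one checks that
$$
(\omega-p)_t+\Big(\Big(\frac u2-\lambda\Big)(\omega-p)+\frac\rho2\Big)_x=0 .
$$
Therefore \eqref{conserved} holds for all $t$ when $\mu\ge1$. For fixed $t$,
both sides are harmonic in the half plane $\mu^2>\sup_x\rho(t,x)$, so they
agree there. Finally, \eqref{conserved} shows that $\Lambda<0$ for $\mu\ge1$.
Since $\Lambda$ is the Poisson integral of its continuous boundary values, it
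is negative on a real interval.
\end{proof}

\section{Eigenvalues for a chirped potential}\label{sec:eigen}

In this section we prove Theorem \ref{thm:main}. Fix a vacuum datum
$(\rho_*,u_*)$, with exponent $\Lambda_*$. By Lemma \ref{lem:Lambda} we can
choose $\lambda_0\in\R$ such that
\begin{equation}\label{lambda0}
\Lambda_*(\lambda_0)<0,\qquad\lambda_0+u_*(x_*)/2\ne0 .
\end{equation}
There are $R_0,K_0$ for which \eqref{tails} holds for all data in $\cB$. Let
$K,\mu_0$ be given by Proposition \ref{prop:lower}. Since $\Lambda_*$ is
continuous, we may fix $0<\mu<\min(\mu_0,1)$ so small that
\begin{equation}\label{gapstar}
\Lambda_*(\lambda_1)<-K\mu,\qquad\lambda_1=\lambda_0+i\mu .
\end{equation}
By the proposition and the continuous dependence of $\Lambda$ on the datum,
there is an open neighborhood of $(\rho_*,u_*)$ in which every element of
$\cB_+$ satisfies
\begin{equation}\label{gap}
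\Lambda(\lambda_1)<-K\mu\le\lim_{h\to0}h\log|a(\lambda_1)| .
\end{equation}
Thus the true scattering coefficient is exponentially larger than its WKB
approximation. We define $\cO$ as the intersection of $\cB_+$ with the union of
these neighborhoods, taken over all vacuum data.

The set $\cO$ is open in $\cB_+$. To see that it is dense, take
$(\rho_0,u_0)\in\cB_+$ and put
$$
\rho_{s,\ve}(x)=\rho_0(x)\,\frac{(x-s)^2+\ve^2}{(x-s)^2+9},\qquad s\in\R .
$$
Since $(1+|x|)^6\rho_0\to0$ at infinity, $\rho_{s,0}\to\rho_0$ in $\cY$ as
$s\to\infty$. For large $s$ the pair $(\rho_{s,0},u_0)$ is a vacuum datum, and
then $(\rho_{s,\ve},u_0)\in\cO$ for all small $\ve>0$.

It remains to derive (a)--(c) from \eqref{gap}. The constant $c$ may decrease
from one step to the next.

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
By \eqref{decay} there is a $T$ such that $\sup_x\rho(t,x)<\mu^2$ for $t\ge T$.
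For such $t$, \eqref{conserved} and \eqref{gap} provide a compact interval $I$
with
$$
\int_I(|\im\omega|-\mu)\,dx<-K\mu\qquad\text{at }\lambda=\lambda_1 .
$$
If $(\rho^h,u^h)$ converged to $(\rho,u)$ uniformly on $I$ along a sequence,
then Proposition \ref{prop:upper} would contradict the second inequality in
\eqref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $N(h)$ be the number of zeros of $a$ in the rectangle
$$
\Omega=\{|\re\lambda-\lambda_0|<1,\ \mu/2<\im\lambda<2\},
$$
and suppose that $hN(h)\to0$ along a sequence. The functions $v_h=h\log|a|$ are
subharmonic and nonpositive. By Lemmas \ref{lem:large} and \ref{lem:Lambda}
they converge to $\Lambda$ for $\im\lambda>1$. The compactness theorem for
subharmonic functions \cite[Theorem 4.1.9]{Ho} gives a subsequence which
converges in $L^1_{\mathrm{loc}}(\Omega)$ to a subharmonic function $v$, with
$\limsup v_h\le v$ at every point.

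The measure $\Delta v_h$ has mass $2\pi hN(h)$ in $\Omega$, so $v$ is harmonic.
As $v=\Lambda$ for $\im\lambda>1$, we get $v=\Lambda$ in all of $\Omega$. Then
$\limsup v_h(\lambda_1)\le\Lambda(\lambda_1)$, contrary to \eqref{gap}. Hence
$\liminf_{h\to0}hN(h)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Fix $t\ge0$ and write $P(h)=P_0+iH$. Here $P_0$ is the selfadjoint diagonal
part, and $H$ is multiplication by a Hermitian matrix with eigenvalues
$\pm|\psi(t,x)|$. By (a) and the conservation of $a$, the operator $P(h)$ has
an invariant subspace of dimension $N=\lceil c/h\rceil$ on which its
eigenvalues $\zeta_1,\dots,\zeta_N$ lie in $\Omega$. Choose an orthonormal
basis $w_1,\dots,w_N$ of this subspace in which the matrix $B$ of $P(h)$ is
upper triangular, and put $m=h\sum|w_k|^2$. Since
$\im\zeta_k=\langle Hw_k,w_k\rangle$, we have
\begin{equation}\label{trace}
\frac{c\mu}2\le\int|\psi|\,m\,dx .
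\end{equation}
Above the diagonal, the entries of $B$ coincide with those of $B-B^*$, which
are $2i\langle Hw_k,w_l\rangle$. Therefore
$\sum\|P(h)w_k\|_2^2\le\sum|\zeta_k|^2+4\sum\|Hw_k\|_2^2$, and so
$$
h^3\sum\|w_k'\|_2^2=h\sum\|P_0w_k\|_2^2\le C+C\int|\psi|^2m\,dx .
$$
The Lieb--Thirring inequality \cite{LT} states that
$\int(\sum|w_k|^2)^3dx\le C\sum\|w_k'\|_2^2$ for orthonormal functions. Since
$\|m\|_1\le C$, it gives
$$
\|m\|_3^3\le C+C\|\psi\|_4^2\,\|m\|_2\le C+C\|\psi\|_4^2\,\|m\|_3^{3/4}.
$$
If $\|\psi\|_4\le1$, it follows that $\|m\|_3\le C$, and hence
$\|m\|_{4/3}\le C$. Then \eqref{trace} gives $\|\psi\|_4\ge c\mu/(2C)$. The
constants do not depend on $t$ or $h$, which proves the first estimate in (b).

For the second estimate we use the virial identities
$$
\frac{d^2}{dt^2}\int x^2\rho^h\,dx=4E^h+\int|\psi|^4dx,\qquad
\frac{d^2}{dt^2}\int x^2\rho\,dx=4E+\int\rho^2dx .
$$
The conserved energies are $E=\frac12\int(\rho_0u_0^2-\rho_0^2)\,dx$ and
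$E^h=E+\frac12h^2\|A'\|_2^2\ge E$. The two moments and their first derivatives
agree at $t=0$. By \eqref{decay} and conservation of mass,
$\int\rho^2dx\le C/(1+t)$. Thus
$$
\int x^2(\rho^h-\rho)\,dx\ge\int_0^t(t-s)\Big(c-\frac C{1+s}\Big)ds
\ge\frac{ct^2}4
$$
for $t\ge T$, after increasing $T$.
\end{proof}

\section{Potentials with a finite catastrophe time}\label{sec:finite}

To prove Theorem \ref{thm:finite} we add to \eqref{example} a distant, wide and
slowly contracting lobe. The following maximum principle shows that this forces
a catastrophe.

\begin{lem}\label{lem:maxprinciple}
Let $(\rho_0,u_0)$ be admissible. If $u_0'<0$ at a point where $\rho_0$ attains
its maximum over $\R$, then $t_0<\infty$.
\end{lem}

\begin{proof}
Suppose that $t_0=\infty$. Along particle paths we have
$\rho=\rho_0\exp(-\int u_x\,dt)$. Hence $V=1/\rho$ is positive and tends to
infinity as $|x|\to\infty$, uniformly on bounded time intervals. By
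\eqref{euler}, $(\partial_t+u\partial_x)^2V=V\rho_{xx}$. This says that $V$ is
annihilated by the elliptic operator
$$
(\partial_t+u\partial_x)^2+\rho\,\partial_x^2-2\rho^2V_x\,\partial_x,
$$
which also annihilates affine functions of $t$. The maximum principle on
$[0,T']\times\R$ gives $V\ge(1-t/T')\min V(0,\cdot)$. Letting $T'\to\infty$, we
find that $\rho\le\max\rho_0$ everywhere. But $\rho_t=-\rho_0u_0'>0$ at the
given point at $t=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $\rho_*=\kappa^2x^2e^{-x^2}$ and $u_*=x$, with $\kappa$ so small that this
is a vacuum datum and $\kappa<1/2$. For large integers $n$ put
\begin{equation}\label{sequence}
\rho_n=\kappa^2(x^2+n^{-2})e^{-x^2}+e^{-\sigma^2},\qquad
u_n=n\tanh\frac xn-\sigma e^{-\sigma^2},\qquad\sigma=\frac xn-n .
\end{equation}
These data are admissible, and they converge to $(\rho_*,u_*)$ locally
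uniformly in $D$. Choose $\lambda_0$ as in \eqref{lambda0}. Then \eqref{tails}
holds with constants independent of $n$. Indeed, the second lobe has mass
$n\sqrt\pi$, and all but an exponentially small part of it lies in $x\ge n$,
where $u_n\ge n/2$.

Let $K,\mu_0$ be given by Proposition \ref{prop:lower}, and fix $\mu<\mu_0$
such that \eqref{gapstar} holds. By \eqref{decay} and \eqref{conserved} there
are a time $T$ and a compact interval $I$ such that the solution of
\eqref{euler} with datum $(\rho_*,u_*)$ satisfies
\begin{equation}\label{strict}
\sup_I\rho(T,\cdot)<\mu^2,\qquad
\int_I(|\im\omega|-\mu)\,dx<-K\mu\quad\text{at }(t,\lambda)=(T,\lambda_1).
\end{equation}

Now let $T_1>T$. We claim that for large $n$ the solution with datum
\eqref{sequence} exists on $[0,T_1+1)$, and that at time $T$ it converges
uniformly on $I$ to the solution with datum $(\rho_*,u_*)$. We solve
\eqref{lagr} near each $\xi_0\in\R$, distinguishing two cases by means of a
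large constant $L$.

Suppose first that $|\xi_0|\ge L$ and $n\ge L$, and put
$\ell=\min(|\xi_0|,n)/8$. In the disc $|\xi-\xi_0|<2\ell$ we have
$|\im\xi|<n/4$ and $|\im\xi|\le|\re\xi|/3$. In this disc, therefore,
$$
|\rho_n|\le C,\qquad|u_n'|\le2,\qquad\re u_n'\ge-C/n,
$$
with an absolute constant $C$. Write $X=\xi+tu_n(\xi)+\ell Y$ and use
$(\xi-\xi_0)/\ell$ as the space variable. Then $j=\ell Y_\xi$ and $y=Y_t$
satisfy \eqref{ck} with
$$
\tau=t,\qquad\gamma=0,\qquad J_0=1+tu_n',\qquad r=\rho_n/\ell^2,\qquad y_0=0 .
$$
Lemma \ref{l:dummy} applies with $\tau_1=T_1+1$ once $L$ and $n$ are large
enough in terms of $T_1$.

Having fixed $L$, suppose next that $|\xi_0|\le L$. For large $n$ the datum
\eqref{sequence} is arbitrarily close to $(\rho_*,u_*)$ in the disc
$|\xi-\xi_0|<2$. So we can use the substitution \eqref{lens}, and Lemma
\ref{lem:ck} gives a solution for all $t\ge0$. As $n\to\infty$ it converges to
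the solution with datum $(\rho_*,u_*)$.

As before, the local solutions agree on overlaps. They define a real analytic
solution with $X_\xi\ge1/4$ and with $X_{t\xi}$ bounded, so $t_0>T_1$. We may
assume $L$ so large that, for the datum $(\rho_*,u_*)$, the particles lying in
$I$ at time $T$ come from $|\xi|<L-1$. The claim follows.

For large $n$, the strict inequalities \eqref{strict} therefore hold also for
the solution with datum \eqref{sequence}, whose density is positive. If
$(\rho^h,u^h)(T,\cdot)$ converged to this solution uniformly on $I$ along a
sequence, then Proposition \ref{prop:upper} would give
$\limsup h\log|a(\lambda_1)|<-K\mu$ along that sequence. This contradicts
Proposition \ref{prop:lower}.

Finally, $\max\rho_n\ge1$, while the first term of $\rho_n$ is less than $1/2$.
So the maximum is attained at a point where $\sigma=o(1)$ as $n\to\infty$. At
that point $u_n'=-(1+o(1))/n<0$, and Lemma \ref{lem:maxprinciple} gives
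$t_0<\infty$.
\end{proof}

\appendix
\section{Holomorphic amplitudes}

\begin{proof}[Proof of Proposition \ref{prop:positive}]
Let $\xi=x/(1+t)$, and let $\tau$ be as in \eqref{lens}. We look for $\psi$ in
the form
$$
\psi=(1+t)^{-1/2}\,q(\tau,\xi)\,
\exp\frac ih\Big(\frac{x^2}{2(1+t)}+\phi(\tau,\xi)\Big),
\qquad \phi_\xi=(1+t)^{1/2}y,
$$
with $q$ complex and $\phi$ real. This solves the NLS equation, for a suitable
primitive $\phi$, provided that
\begin{equation}\label{grenier}
y_\tau+\frac y{2-\tau}=-yy_\xi+(|q|^2)_\xi,\qquad
q_\tau-\frac{ih}4(2-\tau)q_{\xi\xi}=-yq_\xi-\frac12y_\xi q .
\end{equation}
The data are $y=u_0-\xi$ and $q=q_0$. For $h=0$ the same system describes the
solution of \eqref{euler}, with $\rho=|q|^2/(1+t)$ and $u=\xi+(1+t)^{-1/2}y$.

Let $\hat F(\tau,k)$ denote the Fourier transform in $\xi$. For
$\nu\in\{1,\frac12\}$ put $\chi=\exp(\nu(1-\tau/4)|k|)$ and
$$
\|F\|_\nu=\Big\|\sup_{0\le\tau<2}\chi|\hat F|
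+\int_0^2\chi|k||\hat F|\,d\tau\Big\|_{L^1\cap L^2(dk)} .
$$
The propagators of the left sides of \eqref{grenier} are Fourier multipliers of
modulus at most one. Moreover,
$\chi(\tau,k)=e^{-\nu(\tau-\tau')|k|/4}\chi(\tau',k)$, and $\chi$ is
submultiplicative in $k$. By Young's inequality, the Duhamel integral of a term
$FG_\xi$ therefore has norm at most $C\|F\|_\nu\|G\|_\nu$, uniformly in $h$.

The Fourier transforms of the data are $O(\delta^{1/2}e^{-3|k|/2})$. Hence, for
small $\delta$ and $0\le h\le1$, the contraction principle gives a solution
$(y^h,q^h)$ on $[0,2)$ whose norm $\|\cdot\|_1$ is $O(\delta^{1/2})$. The
corresponding $\psi$ is bounded and square integrable, so it is the solution of
the initial value problem.

Now subtract the equations for $h$ and for $0$. The term $hq^h_{\xi\xi}$
contributes $O(h)$ in the norm $\|\cdot\|_{1/2}$, so the same bilinear estimate
gives
$$
\|y^h-y^0\|_{1/2}+\|q^h-q^0\|_{1/2}=O(h).
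$$
This implies the assertions about $\rho^h$ and $u^h$. Finally, an eigenvalue of
$P(h)=P_0+iH$ satisfies $\im\lambda\le\|\psi(t)\|_\infty\le C(1+t)^{-1/2}$ for
every $t$. So there is none in the upper half plane.
\end{proof}

\end{document}
```

Correction: in the proof of Theorem 1.3 (Section 5), `\ref{l:dummy}` should read `\ref{lem:ck}`, that is, Lemma 3.1.
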